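\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumitem,esint}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\St}{\mathbb{S}^2}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\boldsymbol}
\newcommand{\bm}{\bs m}\newcommand{\bh}{\bs h}\newcommand{\bk}{\bs k}
\newcommand{\be}{\bs e}\newcommand{\bn}{\bs n}\newcommand{\bg}{\bs g}
\newcommand{\bx}{\bs x}\newcommand{\by}{\bs y}\newcommand{\bz}{\bs z}
\newcommand{\bv}{\bs v}\newcommand{\bw}{\bs w}\newcommand{\bb}{\bs b}
\newcommand{\bc}{\bs c}\newcommand{\bA}{\bs A}\newcommand{\bM}{\bs M}
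\newcommand{\bK}{\bs K}\newcommand{\bG}{\bs G}\newcommand{\bJ}{\bs J}
\newcommand{\bxi}{\bs\xi}\newcommand{\bphi}{\bs\varphi}
\newcommand{\btau}{\bs\tau}\newcommand{\bnu}{\bs\nu}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\vv}{\mathsf{v}}\newcommand{\ee}{\mathsf{e}}
\newcommand{\etaN}{\eta_{\rm N}}\newcommand{\Ttr}{T^{\rm tr}}

\title[The nucleation field of polyhedral ferromagnets]{Edges, corners, and Brown's paradox: the nucleation field of large polyhedral ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setlength\parindent{0pt}

\begin{abstract}
We study the micromagnetic energy of a uniaxial polyhedral crystal in a reverse field. In a hard ellipsoid, the saturated state stays stable up to fields close to the anisotropy field, whatever the size. This is Brown's paradox, and it has long been debated whether edges and corners remove it. We let the size $L$ and the quality factor $Q$ diverge together, with $(\log L)/Q\to s$, and we reduce the question to an ordinary differential equation in $\R^3$. For a class of prisms including cubes and hexagonal prisms, we determine the limit of the nucleation field for every $s>0$ and show that it decays exponentially to zero as $s\to\infty$. For every polyhedron, we find the leading correction to Brown's value for small $s$.
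\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Motivation}
A permanent magnet relies on the persistence of an almost uniform magnetization when a field is applied against it. The field at which this state is lost and a reversed nucleus must form is called the nucleation field. In 1945, Brown \cite{brown} showed that, in a perfect ellipsoidal crystal, the nucleation field is at least the anisotropy field minus the demagnetizing field, independently of the size of the crystal. Real crystals reverse at much smaller fields, and large ones reverse more easily than small ones. This discrepancy is known as Brown's paradox (see, e.g., \cite{aharoni}).

Crystals are not ellipsoids, and the stray field of a uniformly magnetized polyhedron diverges logarithmically at its edges. Shtrikman and Treves \cite{shtrikman.treves} proposed in 1960 that this divergence resolves the paradox. The proposal is hard to test because the magnetization does not stay uniform. It bends near an edge, the bending changes the singular field, and exchange cuts off both effects at a small scale. In this paper we solve this feedback problem for hard materials and deduce how the nucleation field depends on size and shape.

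\subsection{The variational model}
The crystal occupies the region $L\Omega$, where $\Omega\subset\R^3$ is fixed, and its easy axis is $\be_3$. Let $A$, $K$, and $K_{\rm d}$ be the exchange, anisotropy, and stray-field constants. Set $\ell\coloneqq\sqrt{A/K}$ and let $Q\coloneqq K/K_{\rm d}$ be the quality factor. In units of $2KL^3$, the Landau--Lifshitz energy of a magnetization $\bm\colon\Omega\to\St$ is
\begin{equation}\label{eq:E}
\cE(\bm)\coloneqq\int_\Omega\left(\frac{\eps^2}{2}|D\bm|^2+\frac12(1-m_3^2)+\eta\, m_3\right)\dd\bx+\frac{\kappa}{2}\int_{\R^3}|\cH\bm|^2\dd\bx,
\end{equation}
where $\eps\coloneqq\ell/L$ and $\kappa\coloneqq 1/Q$. The number $\eta\geq0$ is the strength of the reverse field in units of the anisotropy field. The stray field $\cH\bm\in L^2(\R^3;\R^3)$ is determined by
\[
\mathrm{curl}\,\cH\bm=\bs 0,\qquad \mathrm{div}\,(\cH\bm+\chi_\Omega\bm)=0\qquad\text{in $\R^3$.}
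\]
We call $\bm$ unreversed if $m_3\geq0$. The nucleation field $\etaN(\eps,\kappa)$ is the infimum of the values of $\eta$ for which $\cE$ has no unreversed stable equilibrium. For an ellipsoid with a principal axis along $\be_3$, Brown's theorem gives $\etaN\geq1-\kappa$ for all $\eps>0$.

\subsection{Review of the most relevant literature}
The role of corners has been studied mainly by experiment and simulation. Hartmann \cite{hartmann} supported the explanation of \cite{shtrikman.treves} with observations on iron whiskers. The bent, or flower, state of a cube was computed in \cite{schabes.bertram}, and the size dependence of its nucleation field in \cite{schmidts.kronmueller}. On the other side, \cite{rave,thiaville} argued that exchange compensates the singularity, so that a corner need not trigger reversal by itself.

Closest to our work is \cite{bance}, where the computed coercive field of a polyhedral grain is fitted to a logarithmic law in the grain size and the decay is attributed to the field near the edges. The picture of a local Stoner--Wohlfarth switching \cite{stoner.wohlfarth} driven by this field is common in that literature, and we owe it to these works. See \cite{fischbacher} for a review and \cite{size.shape} for a recent numerical comparison of shapes.

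On the mathematical side, local minimizers of \eqref{eq:E} have been described for small particles \cite{desimone.small,alouges}. For large bodies, the theory of \cite{james.kinderlehrer,desimone.large} mostly concerns minimizing sequences. The paradox is revisited in \cite{james.kinderlehrer} through nonlinear stability, and in \cite{balakrishna.james} through large localized disturbances. We are not aware of any rigorous result on the size dependence of the nucleation field of a large polyhedron.

\subsection{Contributions of the paper}
The stray field has size $\kappa$, but its singular part builds up over all length scales between $\eps$ and $1$. The relevant regime is therefore
\begin{equation}\label{eq:regime}
\kappa\to0,\qquad \kappa\log\frac1\eps=\frac{\log(L/\ell)}{Q}\to s\in[0,\infty].
\end{equation}
We regard the field felt at distance $e^{-t/\kappa}$ from a point of the crystal as a function $\bk(t)$. In the limit, it solves
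\begin{equation}\label{eq:intro-ode}
\bk'=\bA\,\bM(\bk),\qquad \bk(0)=-\eta\be_3.
\end{equation}
Here $\bM(\bk)$ is the Stoner--Wohlfarth response to the field $\bk$, and $\bA$ is a matrix that depends only on the vertex or edge seen at that scale.

Theorem \ref{thm:existence} produces an unreversed strict local minimizer if all solutions of \eqref{eq:intro-ode} stay in the domain of $\bM$ up to time $s$. Theorem \ref{thm:nonexistence} shows that no unreversed stable equilibrium exists if one solution crosses the Stoner--Wohlfarth astroid transversally before time $s$. No symmetry, regularity, or ansatz is imposed on the equilibria. Both theorems hold for arbitrary polyhedra, convex or not. Theorem \ref{thm:polyhedra} deduces from them that every polyhedron falls short of Brown's value by an explicit multiple of $s^{2/3}$ when $s$ is small.

For prisms, the two criteria match. Theorem \ref{thm:prisms} shows that $\etaN$ converges to a number $\eta_*(s)$ that is determined by quadratures. For the cube, and for every rectangular box,
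\[
\eta_*(s)\sim\frac12\,e^{-s/\pi}\quad\text{as $s\to\infty$,}\qquad\text{and}\qquad\lim_{Q\to\infty}\limsup_{L\to\infty}\etaN=0.
\]
Thus, for hard materials, edges and corners do remove the paradox for the nucleation field, without any defect. They do so only when $\log(L/\ell)$ is large compared with $Q$, and they do not lower Brown's value when it is small compared with $Q$.

\subsection{Comments and outlook}
The decay to zero is a nonlinear effect. In a prism, the edges perpendicular to the easy axis carry the strongest singularity of the uniform state. Yet, away from the vertices, they cause no nucleation for $\eta<1/2$ (see the end of Subsection \ref{subsec:prisms}). The decay comes from the edges parallel to the easy axis, along which the uniform state has no singularity at all. A vertex tilts the magnetization slightly, and such an edge amplifies the tilt as a power of the distance. At the sizes simulated in \cite{size.shape}, no nucleation is reported along these edges.

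Three techniques are adapted from other settings. Following a logarithmically growing quantity from scale to scale is familiar from \cite{andersson,mazya.mcowen}. Subtracting the equation from the stability inequality goes back to \cite{crandall.rabinowitz}. The use of a positive component of $\bm$ to prove stability is in the spirit of \cite{jaeger.kaul}.

Our results have two limitations. They are asymptotic as $Q\to\infty$ and give no rate. Also, they concern nucleation: we do not prove that the reversed nucleus spreads through the crystal, which would identify $\etaN$ with the coercive field.

\subsection{Structure of the paper}
Section \ref{sec:main} contains the definitions and the main statements. Section \ref{sec:prelim} provides the tools concerning the Stoner--Wohlfarth problem, the stray field, and the variations of the energy. The main results are proved in Section \ref{sec:proofs}.

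\subsection{Notation}
We write $\bz=(\bz_\perp,z_3)\in\R^2\times\R$ and identify $\R^2$ with the horizontal plane. For $\bz\in\St$, we write $\bz=(\sin\theta\,\bn,\cos\theta)$ with $|\bn|=1$, and we set $\btau\coloneqq(\cos\theta\,\bn,-\sin\theta)$ away from the poles. Maps on $\Omega$ are extended by zero. The symbol $\fint$ denotes an average, and $t_+\coloneqq\max\{t,0\}$. The positive constants $c$ and $C$ may vary between occurrences and never depend on $\eps$ or $\kappa$.

\section{Setting and main results}\label{sec:main}

\subsection{Setting}
Throughout, $\Omega$ is a polyhedron. By this we mean a bounded Lipschitz domain whose boundary consists of finitely many planar polygons that meet only along common edges and vertices. We take $\eps,\kappa\in(0,1)$. For $\bm\in H^1(\Omega;\St)$, we define
\[
\bh\coloneqq-\eta\be_3+\kappa\,\cH\bm,\qquad\lambda\coloneqq m_3^2+\bh\cdot\bm-\eps^2|D\bm|^2,
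\]
and, for $\bxi\in H^1\cap L^\infty(\Omega;\R^3)$,
\[
\cQ_{\bm}(\bxi)\coloneqq\int_\Omega\left(\eps^2|D\bxi|^2+\lambda|\bxi|^2-\xi_3^2\right)\dd\bx+\kappa\int_{\R^3}|\cH\bxi|^2\dd\bx.
\]

\begin{definition}[Stable equilibria and nucleation field]
A map $\bm\in H^1(\Omega;\St)$ is an equilibrium if
\begin{equation}\label{eq:EL}
\int_\Omega\left(\eps^2D\bm:D\bxi-(m_3\be_3+\bh)\cdot\bxi\right)\dd\bx=0
\end{equation}
for all $\bxi\in H^1\cap L^\infty(\Omega;\R^3)$ with $\bxi\cdot\bm=0$. It is stable if, in addition, $\cQ_{\bm}(\bxi)\geq0$ for all such $\bxi$. It is unreversed if $m_3\geq0$ almost everywhere. We set
\[
\etaN(\eps,\kappa)\coloneqq\inf\{\eta\geq0:\ \text{$\cE$ has no unreversed stable equilibrium}\}.
\]
\end{definition}

The left-hand side of \eqref{eq:EL} and $\cQ_{\bm}(\bxi)$ are the first two derivatives of $\cE$ along $(\bm+t\bxi)/|\bm+t\bxi|$ at $t=0$. Hence, local minimizers in $H^1$ or in $L^\infty$ are stable equilibria.

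Next, we describe the limit problem. Set
\begin{align*}
\cD&\coloneqq\left\{\bk\in\R^3:\ k_3>-\big(1-|\bk_\perp|^{2/3}\big)_+^{3/2}\right\},\\
\Sigma&\coloneqq\left\{\bk\in\R^3:\ -1<k_3<0,\ \ |\bk_\perp|^{2/3}+|k_3|^{2/3}=1\right\}.
\end{align*}
The surface $\Sigma\subset\partial\cD$ is the lower half of the Stoner--Wohlfarth astroid, without its cusps. For $\bk\in\cD\cup\Sigma$, there is exactly one angle $\theta=\theta(\bk)\in[0,\pi/2)$ such that
\begin{equation}\label{eq:SW}
\sin\theta+k_3\tan\theta=|\bk_\perp|,\qquad\varrho\coloneqq\cos^2\theta+\frac{k_3}{\cos\theta}\geq0.
\end{equation}
Indeed, the derivative of $\sin\theta+k_3\tan\theta$ is $\varrho/\cos\theta$. The supremum of this function is $(1-|k_3|^{2/3})^{3/2}$ if $-1<k_3\leq0$, and it is infinite if $k_3>0$. We have $\varrho>0$ on $\cD$ and $\varrho=0$ on $\Sigma$. We define
\[
\bM(\bk)\coloneqq\left(\sin\theta\,\frac{\bk_\perp}{|\bk_\perp|},\cos\theta\right),
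\]
with $\bM(\bk)\coloneqq\be_3$ if $\bk_\perp=\bs0$. This map is continuous on $\cD\cup\Sigma$ and smooth on $\cD$. For $\bk\in\cD$, it gives the local minimizer of $\bz\mapsto\frac12(1-z_3^2)-\bk\cdot\bz$ in the upper hemisphere.

To an open cone $\cC$ with apex at the origin, we associate the matrix
\[
\bA_{\cC}\coloneqq\int_{\cC\cap\St}\bK\dd S,\qquad\text{where}\quad\bK(\bz)\coloneqq\frac{3\bz\otimes\bz-|\bz|^2\bs I}{4\pi|\bz|^5}.
\]
We write $\bA_\vv$ and $\bA_\ee$ when $\cC$ is the tangent cone of $\Omega$ at a vertex $\vv$ or along an edge $\ee$. Suppose that $\ee$ has dihedral angle $\omega$ and unit bisector $\bb$, and let $\bc$ be a unit vector orthogonal to $\bb$ and to $\ee$. Integration in spherical coordinates gives
\begin{equation}\label{eq:wedge}
\bA_\ee=\frac{\sin\omega}{2\pi}(\bb\otimes\bb-\bc\otimes\bc).
\end{equation}
In particular, $\bA_\cC$ vanishes for a half-space and for $\R^3$.

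\begin{definition}[Trajectories]
Let $\eta\in[0,1)$. Given a vertex $\vv$, an edge $\ee$ ending at $\vv$, and a switching time $t_1\in[0,\infty]$, the associated trajectory is the maximal solution in $\cD$ of
\begin{equation}\label{eq:ode}
\bk'(t)=\begin{cases}\bA_\vv\bM(\bk(t))&\text{if $t<t_1$,}\\ \bA_\ee\bM(\bk(t))&\text{if $t>t_1$,}\end{cases}\qquad\bk(0)=-\eta\be_3.
\end{equation}
Its maximal time of existence is its lifespan. A trajectory with finite lifespan ends transversally if its end point lies in $\Sigma$ and the left derivative of $|\bk_\perp|^{2/3}+|k_3|^{2/3}$ is positive there. We denote by $T(\eta)$ the infimum of all lifespans, and by $\Ttr(\eta)$ the infimum of the lifespans of the trajectories that end transversally, with $\inf\emptyset\coloneqq\infty$.
\end{definition}

Trajectories have bounded speed, so a trajectory with finite lifespan has an end point in $\partial\cD$. The lifespan is lower semicontinuous in $t_1\in[0,\infty]$, so the infimum $T(\eta)$ is attained. On $\Sigma$, we have $|\bk_\perp|=\sin^3\theta$ and $k_3=-\cos^3\theta$. It follows that the outer normal to $\Sigma$ is the vector $\btau$ at $\bM(\bk)$, and that transversality means $\bk'\cdot\btau>0$.

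\subsection{Main results}
We consider sequences of parameters such that
\begin{equation}\label{eq:seq}
\kappa_j\to0,\qquad s_j\coloneqq\kappa_j\log\frac1{\eps_j}\to s\in[0,\infty],\qquad0\leq\eta_j\to\eta\in[0,1),
\end{equation}
and we write $\cE_j$ for the corresponding energies. The first two results compare $\cE_j$ with the system \eqref{eq:ode}.

\begin{theorem}[Existence of unreversed states]\label{thm:existence}
Assume \eqref{eq:seq} and $s<T(\eta)$. Then, for all large $j$, the energy $\cE_j$ has a stable equilibrium $\bm_j$ with $\bm_j\cdot\be_3\geq c$. Moreover, $\cE_j(\bm)>\cE_j(\bm_j)$ for all $\bm\in H^1(\Omega;\St)$ with $0<\|\bm-\bm_j\|_{L^\infty}\leq c$.
\end{theorem}

\begin{theorem}[Nucleation]\label{thm:nonexistence}
Assume \eqref{eq:seq} and $s>\Ttr(\eta)$. Then, for all large $j$, the energy $\cE_j$ has no unreversed stable equilibrium.
\end{theorem}

As a first consequence, we obtain the leading correction to Brown's value for any shape. Let $a_\Omega$ be the maximum of $|(\bA\be_3)_\perp|$ over all the matrices $\bA=\bA_\vv$ and $\bA=\bA_\ee$.

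\begin{theorem}[General polyhedra]\label{thm:polyhedra}
We have $a_\Omega>0$. For every $\delta>0$, there is $s_0>0$ such that, if $\kappa_j\to0$ and $s_j\to s\in(0,s_0)$, then
\[
\limsup_{j\to\infty}\left|\etaN(\eps_j,\kappa_j)-1+\frac32(a_\Omega s)^{2/3}\right|\leq\delta s^{2/3}.
\]
If $\kappa_j\to0$ and $s_j\to0$, then $\liminf_{j\to\infty}\etaN(\eps_j,\kappa_j)\geq1$.
\end{theorem}

For prisms, we determine the limit of the nucleation field for every $s>0$.

\begin{theorem}[Nucleation field of prisms]\label{thm:prisms}
Let $\Omega=P\times(0,l)$, where $l>0$ and $P$ is a convex polygon with interior angles $\omega_i\in[\pi/2,\pi)$. Set $\sigma\coloneqq\max_i\sin\omega_i$ and
\[
\eta_*(s)\coloneqq\inf\{\eta\in[0,1):\ T(\eta)\leq s\}\quad\text{for $s\in(0,\infty)$},\qquad\eta_*(\infty)\coloneqq0.
\]
Assume \eqref{eq:seq} with $s>0$. For all large $j$, an unreversed stable equilibrium of $\cE_j$ exists if $\eta<\eta_*(s)$, and none exists if $\eta>\eta_*(s)$. In particular,
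\begin{equation}\label{eq:limit}
\lim_{j\to\infty}\etaN(\eps_j,\kappa_j)=\eta_*(s).
\end{equation}
Moreover,
\begin{equation}\label{eq:asymptotics}
1-\eta_*(s)\sim\frac32\left(\frac{s}{2\pi}\right)^{2/3}\quad\text{as $s\to0^+$},\qquad\eta_*(s)\sim\frac12\,e^{-\sigma s/\pi}\quad\text{as $s\to\infty$}.
\end{equation}
\end{theorem}

The function $\eta_*$ depends only on the angles of $P$. In particular, it is the same for all rectangular boxes.

\section{Preliminary results}\label{sec:prelim}

\subsection{The Stoner--Wohlfarth problem}
For $\bz\in\St$ and $\bk\in\R^3$, set
\[
\bG(\bz,\bk)\coloneqq(z_3+k_3)\bz_\perp-z_3\bk_\perp\in\R^2.
\]
We parametrize the open upper hemisphere by $\bz(\bv)\coloneqq(\bv,1)/\sqrt{1+|\bv|^2}$ with $\bv\in\R^2$. Then
\begin{equation}\label{eq:Psi}
\bG(\bz(\bv),\bk)=z_3(\bv)\,D\Psi_{\bk}(\bv),\qquad\Psi_{\bk}(\bv)\coloneqq\sqrt{1+|\bv|^2}+\frac{k_3}{2}|\bv|^2-\bk_\perp\cdot\bv.
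\end{equation}
The eigenvalues of $D^2\Psi_{\bk}$ are $z_3+k_3$ and $z_3^3+k_3$. By \eqref{eq:SW}, the point $\bs V(\bk)\coloneqq\bM_\perp(\bk)/M_3(\bk)$ is a critical point of $\Psi_{\bk}$, at which the smallest eigenvalue is $\varrho\cos\theta$.

The next lemma allows us to exploit stability in the whole hemisphere. Define
\[
\gamma_{\bk}(\theta)\coloneqq\sin\theta\cos\theta-|\bk_\perp|\cos\theta+k_3\sin\theta.
\]

\begin{lemma}[Tangent line inequality]\label{lem:tangent}
Let $\theta_0\in[0,\pi/2)$, $y\coloneqq\theta-\theta_0$, and
\[
\gamma_*(\theta)\coloneqq\sin\theta\cos\theta-\sin^3\theta_0\cos\theta-\cos^3\theta_0\sin\theta.
\]
\begin{enumerate}[label=(\roman*)]
\item We have $\gamma_*\leq0$ on $[0,\pi/2]$ and $\gamma_*-y\gamma_*'>0$ on $(\theta_0,\pi/2]$. If $\theta_0$ ranges in a compact subset of $(0,\pi/2)$, then $\gamma_*-y\gamma_*'\geq cy^2$ on $[\theta_0,\pi/2]$.
\item If $\bk\in\cD\cup\Sigma$ and $\theta_0=\theta(\bk)$, then $\gamma_{\bk}-y\gamma_{\bk}'>0$ on $(\theta_0,\pi/2]$.
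\end{enumerate}
\end{lemma}

\begin{proof}
The function $\sin\theta-\cos^3\theta_0\tan\theta$ attains its maximum $\sin^3\theta_0$ at $\theta_0$. Thus, $\gamma_*\leq0$ and $\gamma_*(\theta_0)=\gamma_*'(\theta_0)=0$. The function $\Gamma\coloneqq\gamma_*-y\gamma_*'$ vanishes at $\theta_0$, and
\[
\Gamma'=-y\gamma_*''=y\sin\theta\cos\theta\left(4-\frac{\sin^3\theta_0}{\sin\theta}-\frac{\cos^3\theta_0}{\cos\theta}\right).
\]
The last factor is concave and tends to $3$ as $\theta\to\theta_0^+$. Hence, $\Gamma$ first increases strictly and then decreases. Since $\pi/2-\theta_0>\cos\theta_0$ and $1-\sin^3\theta_0\geq\cos^2\theta_0$, we have
\[
\Gamma(\pi/2)=-\cos^3\theta_0+(\pi/2-\theta_0)(1-\sin^3\theta_0)>0.
\]
So $\Gamma>0$ on $(\theta_0,\pi/2]$. The quotient $\Gamma/y^2$ is continuous in $(\theta_0,\theta)$ and extends to $\theta=\theta_0$ with the value $\frac32\sin\theta_0\cos\theta_0$. This proves (i).

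In (ii), \eqref{eq:SW} gives $\gamma_{\bk}(\theta_0)=0$ and $\gamma_{\bk}'(\theta_0)=\varrho\geq0$. The difference $\gamma_{\bk}-\gamma_*$ is a linear combination of $\sin\theta$ and $\cos\theta$, so it equals $\varrho\sin y$. As $\sin y-y\cos y\geq0$ on $[0,\pi/2]$, the claim follows from (i).
\end{proof}

\subsection{The stray field across scales}
The operator $-\cH$ is the orthogonal projection onto gradients in $L^2(\R^3;\R^3)$, and it commutes with translations and dilations. Outside the support of $\bs f$, we have $\cH\bs f=\bK*\bs f$. Given a measurable map $\bm\colon\Omega\to\St$, we define the far field
\[
\bh^{(r)}(\bx)\coloneqq-\eta\be_3+\kappa\int_{\{|\bx-\by|>r\}}\bK(\bx-\by)\bm(\by)\dd\by
\]
and the mollified field $\hat\bh\coloneqq\psi_\eps*\bh$, where $\psi_\eps$ is a standard mollifier supported in $B(\bs0,\eps)$.

\begin{lemma}[Oscillation of the field]\label{lem:osc}
For all $\bx\in\R^3$, $r>0$, and $\Lambda\geq1$, we have
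\begin{equation}\label{eq:osc}
\fint_{B(\bx,\Lambda r)}|\bh-\bh^{(r)}(\bx)|^2\dd\by\leq C_\Lambda\kappa^2,
\end{equation}
and
\begin{equation}\label{eq:hat}
|\hat\bh(\bx)-\bh^{(\eps)}(\bx)|+\eps|D\hat\bh(\bx)|\leq C\kappa,\qquad\fint_{B(\bx,\eps)}|\bh-\hat\bh|^2\dd\by\leq C\kappa^2.
\end{equation}
\end{lemma}

\begin{proof}
Split $\bm$ into its parts inside and outside $B(\bx,2\Lambda r)$. The stray field of the inner part has squared $L^2$-norm at most $C(\Lambda r)^3$. The stray field of the outer part has oscillation at most $C$ on $B(\bx,\Lambda r)$, because $|D\bK(\bz)|\leq C|\bz|^{-4}$. Finally, $|\bh^{(2\Lambda r)}(\bx)-\bh^{(r)}(\bx)|\leq C\kappa\log(2\Lambda)$. This proves \eqref{eq:osc}. To obtain \eqref{eq:hat}, convolve $\bh-\bh^{(\eps)}(\bx)$ with $\psi_\eps$ and with $D\psi_\eps$, and use \eqref{eq:osc} with $r=\eps$ and $\Lambda=2$.
\end{proof}

We now zoom in on a sequence of points. Assume \eqref{eq:seq}, let $\bm_j\colon\Omega\to\St$ be measurable with fields $\bh_j$, and let $\bx_j\in\overline\Omega$. For $t\geq0$, set $r_j(t)\coloneqq e^{-t/\kappa_j}$ and
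\[
\bg_j(t)\coloneqq\bh_j^{(r_j(t))}(\bx_j),\qquad\bm_{j,t}(\bz)\coloneqq\bm_j(\bx_j+r_j(t)\bz),\qquad\bh_{j,t}(\bz)\coloneqq\bh_j(\bx_j+r_j(t)\bz).
\]

\begin{lemma}[Passage to logarithmic scales]\label{lem:zoom}
Along a subsequence, there are a Lipschitz map $\bg\colon[0,\infty)\to\R^3$ with $\bg(0)=-\eta\be_3$, a vertex $\vv$, an edge $\ee$ ending at $\vv$, and times $0\leq t_1\leq t_2\leq t_3\leq\infty$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item We have $\bg_j\to\bg$ locally uniformly, and $\bh_{j,t}\to\bg(t)$ in $L^2_{\rm loc}(\R^3;\R^3)$ for every $t\geq0$.
\item Let $t\notin\{0,t_1,t_2,t_3\}$. In every ball and for large $j$, the set $(\Omega-\bx_j)/r_j(t)$ agrees with a translate of a cone $\cC(t)$ by a vector that tends to zero. This cone is the tangent cone at $\vv$ for $t<t_1$, the tangent cone along $\ee$ for $t_1<t<t_2$, and a half-space or $\R^3$ for $t>t_2$.
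\item If, for almost every $t$ in an interval, $\bm_{j,t}$ converges in $L^1_{\rm loc}(\cC(t);\R^3)$ to a constant $\bar\bm(t)$, then $\bg'(t)=\bA_{\cC(t)}\bar\bm(t)$ almost everywhere in that interval.
\end{enumerate}
Any prescribed $\vv$, $\ee$, and $t_1$ occur, with $t_2=\infty$, for a suitable choice of the points $\bx_j$.
\end{lemma}

\begin{proof}
The kernel $\bK$ is even and homogeneous of degree $-3$. Hence, the maps $\bg_j$ are uniformly Lipschitz and
\begin{equation}\label{eq:quotient}
\frac{\bg_j(t+\kappa_j)-\bg_j(t)}{\kappa_j}=\int_{\{1/e<|\bz|<1\}}\bK(\bz)\,\bm_{j,t}(\bz)\dd\bz.
\end{equation}
Also, $|\bg_j(0)+\eta_j\be_3|\leq C\kappa_j$. Claim (i) follows from the Arzel\`a--Ascoli theorem and \eqref{eq:osc}.

Let $d_{1,j}\geq d_{2,j}\geq d_{3,j}$ be the distances from $\bx_j$ to the vertices, to the edges, and to $\partial\Omega$. Along a subsequence, $\kappa_j\log(1/d_{i,j})\to t_i\in[0,\infty]$, and the nearest edge $\ee$ does not depend on $j$. If $t_1>0$, we may assume that $\bx_j$ converges to a vertex $\vv$, which is then an end point of $\ee$. Otherwise, we take either end point. For $t>0$, we have $r_j(t)\to0$. The ratio $d_{i,j}/r_j(t)$ tends to $0$ if $t<t_i$ and to $\infty$ if $t>t_i$. Now, a ball of radius $cd_{1,j}$ around $\bx_j$ meets at most one edge and only the faces adjacent to it, provided that its center is close enough to that edge. Similarly, a ball of radius $cd_{2,j}$ meets at most one face. This gives (ii).

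Under the assumption in (iii), the right-hand side of \eqref{eq:quotient} is bounded and converges to $\bA_{\cC(t)}\bar\bm(t)$ for almost every $t$. We conclude by integrating in $t$ and using dominated convergence. For the last assertion, take $\bx_j\in\ee$ at distance $ce^{-t_1/\kappa_j}$ from $\vv$.
\end{proof}

\subsection{Variations of the energy}
Let $\bm$ be an equilibrium. Testing \eqref{eq:EL} with $\bxi-(\bxi\cdot\bm)\bm$, we get
\begin{equation}\label{eq:EL-full}
\int_\Omega\left(\eps^2D\bm:D\bxi+(\lambda\bm-m_3\be_3-\bh)\cdot\bxi\right)\dd\bx=0\qquad\text{for all $\bxi\in H^1\cap L^\infty(\Omega;\R^3)$.}
\end{equation}
If also $\bm+\bxi$ takes values in $\St$, then $\bm\cdot\bxi=-|\bxi|^2/2$. As $\cE$ is quadratic, \eqref{eq:EL-full} yields
\begin{equation}\label{eq:exact}
\cE(\bm+\bxi)-\cE(\bm)=\tfrac12\cQ_{\bm}(\bxi).
\end{equation}

We will use two families of tangent fields. First, for $\bphi\in H^1\cap L^\infty(\Omega;\R^2)$, the choice $\bxi=(m_3\bphi,-\bm_\perp\cdot\bphi)$ turns \eqref{eq:EL} into
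\begin{equation}\label{eq:EL-J}
\int_\Omega\left(\eps^2\bJ:D\bphi+\bG(\bm,\bh)\cdot\bphi\right)\dd\bx=0,\qquad\bJ\coloneqq m_3D\bm_\perp-\bm_\perp\otimes Dm_3.
\end{equation}
If $\bm=\bz(\bv)$ with $\bv\in H^1\cap L^\infty$, then $\bJ=m_3^2D\bv$ and every tangent field has this form. In that case, \eqref{eq:EL-J} is equivalent to \eqref{eq:EL}.

Second, let $m_3\geq0$ and write $\bm=(\sin\theta\,\bn,\cos\theta)$. The angle $\theta$ is a Lipschitz function of $\bm$. For $\theta_0\in[0,\pi/2)$ and $y\coloneqq(\theta-\theta_0)_+$, so is the field $y\btau$. Thus, $\bxi=f\btau$ is an admissible tangent field whenever $f$ is the product of $y$ and a smooth function. On $\{\theta>0\}$, we have
\begin{gather*}
|D\bm|^2=|D\theta|^2+\sin^2\theta|D\bn|^2,\qquad|D\bxi|^2=|Df|^2+f^2\big(|D\theta|^2+\cos^2\theta|D\bn|^2\big),\\
D\bm:D\bxi=D\theta\cdot Df+f\sin\theta\cos\theta|D\bn|^2,\qquad|\bJ|^2=|D\theta|^2+\sin^2\theta\cos^2\theta|D\bn|^2,
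\end{gather*}
while $D\bm$ and $D\bxi$ vanish almost everywhere on $\{\theta=0\}$. Set
\begin{align*}
W&\coloneqq(1+\eps^2|D\bn|^2)\sin\theta\cos\theta-\bh_\perp\cdot\bn\cos\theta+h_3\sin\theta,\\
W'&\coloneqq(1+\eps^2|D\bn|^2)\cos2\theta+\bh_\perp\cdot\bn\sin\theta+h_3\cos\theta.
\end{align*}
Since $\cH$ is a contraction in $L^2$, every unreversed stable equilibrium satisfies
\begin{equation}\label{eq:polar}
\int_\Omega\left(\eps^2D\theta\cdot Df+Wf\right)\dd\bx=0,\qquad\int_\Omega\left(\eps^2|Df|^2+(W'+\kappa)f^2\right)\dd\bx\geq0
\end{equation}
for all such $f$.

Finally, we recall the local boundedness estimate of De Giorgi and Moser. Let $U\subset\R^3$ be a Lipschitz domain, let $c\leq a\leq C$, and let $B_1\subset B_2$ be concentric balls of radii $1$ and $2$. Suppose that $w\in H^1(U)$ satisfies $\int_UaDw\cdot D\varphi\dd\bx=\int_U(f\varphi+\bs F\cdot D\varphi)\dd\bx$ for all $\varphi\in H^1(U)$ supported in $B_2$. Then
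\begin{equation}\label{eq:degiorgi}
\|w\|_{L^\infty(U\cap B_1)}\leq C\left(\|w\|_{L^2(U\cap B_2)}+\|f\|_{L^2(U\cap B_2)}+\|\bs F\|_{L^\infty(U\cap B_2)}\right).
\end{equation}
This is \cite[Theorem 8.17]{gilbarg.trudinger}, applied near $\partial U$ after a bi-Lipschitz flattening and a reflection. The constant depends on $U$ only through its Lipschitz character, so it is uniform for the domains $\Omega/\eps$.

\section{Proofs}\label{sec:proofs}

\subsection{Existence of unreversed states}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
Let $\cK$ be the set of values taken on $[0,s]$ by all trajectories. Since $s<T(\eta)$, continuous dependence on $t_1\in[0,s]$ shows that $\cK$ is a compact subset of $\cD$. The set $\cD$ is the strict epigraph of a continuous function. Choose a Lipschitz function whose graph lies above $\partial\cD$ and strictly below $\cK$. Define $\Pi$ by first projecting onto a large closed ball and then raising the third coordinate to this graph, if necessary. The map $\Pi\colon\R^3\to\cD$ is Lipschitz, has compact range $\cK'$, and is the identity on a neighborhood $\mathcal U$ of $\cK$.

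The proof has three steps. We omit the index $j$ in the first and in the last one.

\emph{Step 1 (A modified equation).} Write $\bG(\bv,\bk)$ for $\bG(\bz(\bv),\bk)$. By \eqref{eq:Psi}, we have $\bG(\bs V(\bk),\bk)=\bs0$, and there is $\delta>0$ such that
\[
D_{\bv}\bG(\bs V(\bk)+\bw,\bk)\,\bphi\cdot\bphi\geq c|\bphi|^2\qquad\text{for all $\bk\in\cK'$, $|\bw|\leq\delta$, and $\bphi\in\R^2$.}
\]
Given $\bar\bv\in L^2(\Omega;\R^2)$, let $\bh$ be the field of the magnetization $\bz(\bar\bv)$. Set $\bk\coloneqq\Pi(\hat\bh)$ and $\bv_0\coloneqq\bs V(\bk)$. Let $\bar\bw$ be the pointwise projection of $\bar\bv-\bv_0$ onto the closed disc of radius $\delta$, and set $\tilde\bv\coloneqq\bv_0+\bar\bw$ and
\[
a\coloneqq z_3(\tilde\bv)^2,\qquad\bs B\coloneqq\int_0^1D_{\bv}\bG(\bv_0+t\bar\bw,\bk)\dd t,\qquad\bs f\coloneqq\bG(\tilde\bv,\bk+\bh-\hat\bh)-\bG(\tilde\bv,\bk).
\]
By the Lax--Milgram lemma, there is a unique $\bw\in H^1(\Omega;\R^2)$ such that
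\begin{equation}\label{eq:linear}
\int_\Omega\left(\eps^2a\,D(\bv_0+\bw):D\bphi+(\bs B\bw+\bs f)\cdot\bphi\right)\dd\bx=0\qquad\text{for all $\bphi\in H^1(\Omega;\R^2)$.}
\end{equation}
By \eqref{eq:hat}, we have $\eps|D\bv_0|\leq C\kappa$. Also, $|\bs f|\leq C|\bh-\hat\bh|$, so the integral of $|\bs f|^2$ over any ball of radius $\eps$ is at most $C\kappa^2\eps^3$. Fix $\bx_0\in\Omega$ and test \eqref{eq:linear} with $\bw\,e^{-c_0|\bx-\bx_0|/\eps}$, where $c_0>0$ is a small constant. Young's inequality gives
\[
\int_\Omega\left(\eps^2|D\bw|^2+|\bw|^2\right)e^{-c_0|\bx-\bx_0|/\eps}\dd\bx\leq C\kappa^2\eps^3.
\]
We now apply \eqref{eq:degiorgi} in $\Omega/\eps$ to each component of $\bw$, treating $\bs B\bw+\bs f$ as a source. This yields $\|\bw\|_{L^\infty}\leq C\kappa$, uniformly in $\bar\bv$ and $\eps$.

For fixed $\eps$, the map $\bar\bv\mapsto\bv_0+\bw$ has bounded range in $H^1$. It is continuous in $L^2$, because the coefficients of \eqref{eq:linear} are bounded and depend continuously on $\bar\bv$ in measure, the source depends continuously on $\bar\bv$ in $L^2$, and the solution is unique. By Schauder's theorem, it has a fixed point $\bv$. For small $\kappa$, we have $|\bw|\leq\delta$, so $\bar\bw=\bw$ and $\bs B\bw=\bG(\bv,\bk)$. Therefore, $\bm\coloneqq\bz(\bv)$ satisfies \eqref{eq:EL-J} with $\bh$ replaced by $\Pi(\hat\bh)+\bh-\hat\bh$, and
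\begin{equation}\label{eq:close}
\|\bm-\bM(\Pi(\hat\bh))\|_{L^\infty(\Omega)}\leq C\kappa.
\end{equation}
In particular, $m_3\geq c$.

\emph{Step 2 (The modification is inactive).} We claim that $\hat\bh_j(\Omega)\subset\mathcal U$ for large $j$. Otherwise, along a subsequence, there are $\bx_j\in\Omega$ with $\hat\bh_j(\bx_j)\notin\mathcal U$. Apply Lemma \ref{lem:zoom} to these points. For $t<s$, we have $\eps_j/r_j(t)\to0$. Hence, the rescalings of $\hat\bh_j$, being mollifications of $\bh_{j,t}$, converge to $\bg(t)$ in $L^2_{\rm loc}$. By \eqref{eq:close}, we get $\bm_{j,t}\to\bM(\Pi(\bg(t)))$ in $L^1_{\rm loc}(\cC(t))$ for almost every $t\in(0,s)$. Thus,
\[
\bg'=\bA_{\cC(t)}\bM(\Pi(\bg))\qquad\text{almost everywhere in $(0,s)$.}
\]
Since $\bM\circ\Pi$ is Lipschitz, $\bg$ coincides with the trajectory associated with $\vv$, $\ee$, and $t_1$ up to time $\min\{t_2,s\}$. Afterwards, it is constant up to time $s$. So $\bg(s)\in\cK$. On the other hand, $r_j(s_j)=\eps_j$, and \eqref{eq:hat} gives $\hat\bh_j(\bx_j)=\bg_j(s_j)+O(\kappa_j)\to\bg(s)$. This contradiction proves the claim. Consequently, $\Pi(\hat\bh_j)=\hat\bh_j$ in $\Omega$, and $\bm_j$ is an equilibrium.

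\emph{Step 3 (Stability).} Let $\bxi\in H^1\cap L^\infty(\Omega;\R^3)$ and $\bs\zeta\coloneqq\bxi/m_3$. Test \eqref{eq:EL-full} with $(|\bxi|^2/m_3)\be_3$ and use the identity $|D\bxi|^2-Dm_3\cdot D(|\bxi|^2/m_3)=m_3^2|D\bs\zeta|^2$. We obtain
\[
\cQ_{\bm}(\bxi)\geq\int_\Omega\left(\eps^2m_3^2|D\bs\zeta|^2+|\bxi_\perp|^2+\frac{h_3}{m_3}|\bxi|^2\right)\dd\bx.
\]
Suppose that $|\bm\cdot\bxi|\leq\delta'|\bxi|$ with $\delta'\in(0,1)$. Then $|\xi_3|\leq(|\bm_\perp|+\delta')|\bxi|$, so $|\bxi_\perp|^2\geq(m_3^2-3\delta')|\bxi|^2$. As $\varrho\geq c$ on $\cK'$, \eqref{eq:close} gives $m_3^2+\hat h_3/m_3\geq c$ for small $\kappa$. Finally, cover $\Omega$ with bounded overlap by uniformly Lipschitz pieces of diameter comparable to $\eps$. H\"older's inequality, \eqref{eq:hat}, and the embedding of $H^1$ into $L^4$ on each piece give
\[
\int_\Omega|\bh-\hat\bh|\,|\bs\zeta|^2\dd\bx\leq C\kappa\int_\Omega\left(\eps^2|D\bs\zeta|^2+|\bs\zeta|^2\right)\dd\bx.
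\]
Hence, $\cQ_{\bm}(\bxi)\geq c\|\bxi\|_{L^2}^2$ if $\delta'$ and $\kappa$ are small. This applies to tangent fields, so $\bm$ is stable. It also applies if $|\bm+\bxi|=1$ and $|\bxi|\leq2\delta'$, so strict local minimality follows from \eqref{eq:exact}.
\end{proof}

\subsection{Nucleation}
The key point is that an unreversed stable equilibrium follows the Stoner--Wohlfarth law at all scales larger than $\eps$, and that it cannot sustain fields just outside the astroid.

\begin{proposition}[Local rigidity]\label{prop:rigidity}
There is an open set $\mathcal N\supset\Sigma$ with the following property. Let $\bm_j$ be unreversed stable equilibria of $\cE_j$ with $\kappa_j\to0$. Let $B(\by_j,r_j)\subset\Omega$ and $\bk\in\R^3$ satisfy
\[
\frac{\eps_j}{r_j}\to0,\qquad\fint_{B(\by_j,r_j)}|\bh_j-\bk|\dd\bx\to0.
\]
\begin{enumerate}[label=(\roman*)]
\item If $\bk\in\cD\cup\Sigma$, then $\bm_j(\by_j+r_j\,\cdot\,)\to\bM(\bk)$ in $L^1_{\rm loc}(B(\bs0,1);\R^3)$.
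\item If $\bk\in\mathcal N$, then $\bk\in\cD\cup\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
We rescale to the unit ball. Then \eqref{eq:EL-J} and \eqref{eq:polar} hold for compactly supported test functions, with $\eps_j$ replaced by $\eps_j/r_j$. We denote this ratio by $\eps$ and omit the index $j$. Fix $\zeta\in C^\infty_{\rm c}(B(\bs0,1))$ with $\int\zeta^2\dd\bx=1$. Along a subsequence, the push-forwards of $\zeta^2\dd\bx$ under $\bm$ converge weakly to a probability measure $\mu$ on the closed upper hemisphere. We derive two families of constraints on $\mu$ and then draw the conclusions.

\emph{Step 1 (Constraint from stability).} Let $\theta_0\in[0,\pi/2)$ and $y\coloneqq(\theta-\theta_0)_+$. In \eqref{eq:polar}, take $f=\zeta^2y$ in the equation and $f=\zeta y$ in the inequality. Since $D\theta\cdot D(\zeta^2y)=|D(\zeta y)|^2-y^2|D\zeta|^2$, subtracting gives
\[
\int\zeta^2y\,(W-yW')\dd\bx\leq\int y^2\left(\eps^2|D\zeta|^2+\kappa\zeta^2\right)\dd\bx\to0.
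\]
On $\{y>0\}$, the coefficient of $\eps^2|D\bn|^2$ in $W-yW'$ is $\sin\theta\cos\theta-y\cos2\theta$. This is nonnegative, since $\sin\theta\cos\theta$ is concave and nonnegative on $[0,\pi/2]$. The coefficient of $-\bh_\perp\cdot\bn$ is $\cos\theta+y\sin\theta\geq0$. Therefore,
\[
W-yW'\geq\gamma_{\bk}(\theta)-y\gamma_{\bk}'(\theta)-C|\bh-\bk|\qquad\text{on $\{y>0\}$,}
\]
and in the limit
\begin{equation}\label{eq:I}
\int y\,(\gamma_{\bk}-y\gamma_{\bk}')\dd\mu\leq0.
\end{equation}

\emph{Step 2 (Constraint from the equation).} Take $f=\zeta^2\theta$ in the equation in \eqref{eq:polar}. As $\theta\geq\sin\theta\cos\theta$, Young's inequality yields
\[
\eps^2\int\zeta^2|\bJ|^2\dd\bx\leq\eps^2\int\zeta^2\left(|D\theta|^2+\theta\sin\theta\cos\theta|D\bn|^2\right)\dd\bx\leq C.
\]
Hence, $\eps^2\int|\zeta||D\zeta||\bJ|\dd\bx\to0$. Testing \eqref{eq:EL-J} with constant multiples of $\zeta^2$, we obtain
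\begin{equation}\label{eq:II}
\int\bG(\bz,\bk)\dd\mu(\bz)=\bs0.
\end{equation}
Next, given $\bv_0\in\R^2$, consider the smooth map on $\St$ defined by
\[
\bs\Phi(\bz)\coloneqq\frac{\bz_\perp-z_3\bv_0}{\sqrt{z_3^2+|\bz_\perp-z_3\bv_0|^2}}.
\]
In the coordinate $\bv$, it equals $(\bv-\bv_0)/\sqrt{1+|\bv-\bv_0|^2}$, which is the gradient of a convex function. On $\{m_3>0\}$, we have $\bJ=m_3^2D\bv$ with $\bv=\bm_\perp/m_3$, so $\bJ:D(\bs\Phi(\bm))\geq0$. On $\{m_3=0\}$, we have $\bJ=\bs0$ almost everywhere. Testing \eqref{eq:EL-J} with $\zeta^2\bs\Phi(\bm)$ thus gives
\begin{equation}\label{eq:III}
\int\bG(\bz,\bk)\cdot\bs\Phi(\bz)\dd\mu(\bz)\leq0.
\end{equation}

\emph{Step 3 (Proof of (i)).} Take $\theta_0=\theta(\bk)$ and $\bv_0=\bs V(\bk)$. By \eqref{eq:I} and Lemma \ref{lem:tangent}(ii), the measure $\mu$ is supported in the cap $\{\theta\leq\theta_0\}$, which corresponds to the disc $\{|\bv|\leq|\bv_0|\}$. In the interior of this disc, $z_3^3+k_3>\cos^3\theta_0+k_3\geq0$, so $D^2\Psi_{\bk}$ is positive definite. As $D\Psi_{\bk}(\bv_0)=\bs0$, \eqref{eq:Psi} shows that $\bG\cdot\bs\Phi>0$ in the cap, except at $\bM(\bk)$. By \eqref{eq:III}, $\mu$ is the Dirac mass at $\bM(\bk)$. Since $\zeta$ and the subsequence are arbitrary, (i) follows.

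\emph{Step 4 (Proof of (ii)).} Let $k_3$ range in a compact subset of $(-1,0)$, on which the constants below depend. Define $\theta_0$ by $\cos^3\theta_0=|k_3|$ and set $d\coloneqq|\bk_\perp|-\sin^3\theta_0$. If $d\leq0$, then $\bk\in\cD\cup\Sigma$. So it suffices to exclude $0<d<d_0$ for some $d_0>0$.

Assume $0<d<1$. We have $\gamma_{\bk}=\gamma_*-d\cos\theta$. By Lemma \ref{lem:tangent}(i), $\gamma_{\bk}-y\gamma_{\bk}'\geq cy^2-3d$ on $\{y>0\}$. Hence, \eqref{eq:I} and H\"older's inequality give
\[
\int y^3\dd\mu\leq Cd\int y\dd\mu\leq Cd\left(\int y^3\dd\mu\right)^{1/3},\qquad\text{so that}\qquad\int y^3\dd\mu\leq Cd^{3/2}.
\]
Let $Z\coloneqq\{z_3<|k_3|\}$. Since $|k_3|<|k_3|^{1/3}=\cos\theta_0$, we have $y\geq c$ on $Z$, and therefore $\mu(Z)\leq Cd^{3/2}$. Outside $Z$, we have $z_3+k_3\geq0$, so
\[
\bG(\bz,\bk)\cdot\frac{\bk_\perp}{|\bk_\perp|}\leq\gamma_{\bk}(\theta)\leq-d\cos\theta\leq-d|k_3|.
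\]
Now \eqref{eq:II} yields $d|k_3|\leq C\mu(Z)\leq Cd^{3/2}$. This is impossible for small $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonexistence}]
Let $\bk$ be a trajectory with lifespan $t_*<s$ that ends transversally. If its switching time satisfies $t_1\geq t_*$, we may replace $t_1$ by $\infty$. Thus, the matrix in \eqref{eq:ode} equals a constant $\bA$ near $t_*$.

Suppose that unreversed stable equilibria $\bm_j$ exist along a subsequence. Apply Lemma \ref{lem:zoom} with points $\bx_j$ that realize the data $\vv$, $\ee$, and $t_1$ of the trajectory, with $t_2=\infty$. For $t\in(0,s)\setminus\{t_1\}$, we have $\eps_j/r_j(t)\to0$. So Proposition \ref{prop:rigidity} applies, with the field $\bg(t)$, to the balls $\bx_j+r_j(t)B$, for any ball $B$ compactly contained in $\cC(t)$. By its claim (i) and Lemma \ref{lem:zoom}(iii),
\begin{equation}\label{eq:g-ode}
\bg'=\bA_{\cC(t)}\bM(\bg)\qquad\text{a.e. on every subinterval of $(0,s)$ on which $\bg\in\cD\cup\Sigma$.}
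\end{equation}
Solutions in $\cD$ are unique. Hence, $\bg=\bk$ on $[0,t_*)$ and $\bg(t_*)\in\Sigma$.

For $t$ near $t_*$, we have $\bg(t)\in\mathcal N$, so $\bg(t)\in\cD\cup\Sigma$ by Proposition \ref{prop:rigidity}(ii). By \eqref{eq:g-ode} and the continuity of $\bM$, the map $\bg$ is of class $C^1$ near $t_*$. Transversality then gives $|\bg_\perp(t)|^{2/3}+|g_3(t)|^{2/3}>1$ and $g_3(t)<0$ for $t$ slightly larger than $t_*$. This contradicts $\bg(t)\in\cD\cup\Sigma$.
\end{proof}

\subsection{General polyhedra}
The two theorems just proved have the following consequences for $\etaN$. Let $\kappa_j\to0$ and $s_j\to s$. If $T(\eta)>s$ for all $\eta\in[0,\bar\eta)$, then $\liminf_j\etaN(\eps_j,\kappa_j)\geq\bar\eta$. Indeed, otherwise we would find $\eta_j\to\eta<\bar\eta$, along a subsequence, contradicting Theorem \ref{thm:existence}. If $\Ttr(\bar\eta)<s$, then $\limsup_j\etaN(\eps_j,\kappa_j)\leq\bar\eta$ by Theorem \ref{thm:nonexistence}.

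\begin{proof}[Proof of Theorem \ref{thm:polyhedra}]
Suppose that $a_\Omega=0$. Then $\be_3$ is an eigenvector of every $\bA_\ee$. By \eqref{eq:wedge}, every edge with $\omega\neq\pi$ is then vertical or horizontal, and in the second case $\bb$ or $\bc$ is vertical. Each maximal planar face has two non-parallel edges with $\omega\neq\pi$, so it is vertical or horizontal. As $\Omega$ is bounded, some horizontal face meets a vertical one. Along their common edge, neither $\bb$ nor $\bc$ is vertical, which is a contradiction.

Since trajectories have bounded speed, $T$ is bounded below by a positive constant on every interval $[0,\bar\eta]$ with $\bar\eta<1$. This gives the statement for $s=0$. In view of the remarks above, it remains to show that
\begin{equation}\label{eq:small-s}
T(\eta)\sim\Ttr(\eta)\sim\frac1{a_\Omega}\left(\frac{2(1-\eta)}3\right)^{3/2}\qquad\text{as $\eta\to1^-$.}
\end{equation}
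Let $\delta\coloneqq1-\eta$ and consider times $t\leq C\delta^{3/2}$. Along any trajectory, $k_3=-1+\delta+O(\delta^{3/2})$. As $\cos^3\theta>|k_3|$, we have $\bM(\bk)=\be_3+o(1)$ uniformly. Thus, $|\bk_\perp(t)|\leq(a_\Omega+o(1))t$. At these heights, $\partial\cD$ coincides with $\Sigma$ and is given by $|\bk_\perp|=(1+o(1))(2\delta/3)^{3/2}$. This proves the lower bound for $T(\eta)$.

Now let $\bA$ attain the maximum in the definition of $a_\Omega$, and take the trajectory that uses only $\bA$, by choosing $t_1=0$ or $t_1=\infty$. Then $\bk_\perp(t)=t\,((\bA\be_3)_\perp+o(1))$. Hence, this trajectory reaches $\Sigma$ at the time in \eqref{eq:small-s}, up to a factor $1+o(1)$. At its end point, $\bk'\cdot\btau=a_\Omega+o(1)>0$. This proves the upper bound for $\Ttr(\eta)\geq T(\eta)$.
\end{proof}

\subsection{Prisms}\label{subsec:prisms}
Let $\Omega$ be as in Theorem \ref{thm:prisms}. Consider a top vertex $\vv$ at which $P$ has angle $\omega$ and outer bisector $\bb$. Let $\bc$ be a horizontal unit vector orthogonal to $\bb$, and set
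\[
\alpha\coloneqq\frac{\sin\omega}{2\pi},\qquad\beta\coloneqq\frac{\sin(\omega/2)}{2\pi}.
\]
The tangent cone at $\vv$ is one half of the wedge along the vertical edge. Integration in spherical coordinates gives
\[
\bA_\vv=\frac\alpha2(\bb\otimes\bb-\bc\otimes\bc)+\beta(\bb\otimes\be_3+\be_3\otimes\bb).
\]
By \eqref{eq:wedge}, the vertical edge has the matrix $\alpha(\bb\otimes\bb-\bc\otimes\bc)$. A horizontal edge at $\vv$ has the matrix $(\bnu\otimes\be_3+\be_3\otimes\bnu)/(2\pi)$, where $\bnu$ is the outer normal of the corresponding side of $P$, and $\bb\cdot\bnu=\sin(\omega/2)$. In particular, $a_\Omega=1/(2\pi)$. The matrices for a bottom vertex are conjugate to these by the rotation through $\pi$ about $\be_3$. This rotation commutes with $\bM$ and fixes $-\eta\be_3$, so we only need to consider top vertices.

Along a trajectory, let $p\coloneqq|\bk_\perp|$, and let $\theta$ and $\varrho$ be as in \eqref{eq:SW}. Then
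\begin{equation}\label{eq:coordinates}
p=\sin^3\theta+\varrho\sin\theta,\qquad k_3=-\cos^3\theta+\varrho\cos\theta.
\end{equation}
Differentiating, we obtain
\begin{equation}\label{eq:planar}
\varrho\,\theta'=F,\qquad\varrho'=R-3\sin\theta\cos\theta\,\theta',
\end{equation}
where $F\coloneqq p'\cos\theta-k_3'\sin\theta=\bk'\cdot\btau$ and $R\coloneqq p'\sin\theta+k_3'\cos\theta$.

Before the switching time, and on the vertical edge, we have $\bk_\perp=p\bb$. On a horizontal edge, $\bk_\perp$ moves in the direction $\bnu$, starting from $p_1\bb$, where $p_1\coloneqq p(t_1)$. There, the quantity $\chi\coloneqq\bnu\cdot\bk_\perp/p$ satisfies
\begin{equation}\label{eq:chi}
\chi^2=1-\cos^2(\omega/2)\,\frac{p_1^2}{p^2}\in[1/2,1],
\end{equation}
because $p\geq p_1$ and $\omega\geq\pi/2$. The three possible phases of a trajectory are summarized as follows.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{l|c|c|c|c}
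&p'&k_3'&F&R\\\hline
\text{vertex}&\frac\alpha2\sin\theta+\beta\cos\theta&\beta\sin\theta&\frac\alpha4\sin2\theta+\beta\cos2\theta&\frac\alpha2\sin^2\theta+\beta\sin2\theta\\
\text{vertical edge}&\alpha\sin\theta&0&\alpha\sin\theta\cos\theta&\alpha\sin^2\theta\\
\text{horizontal edge}&\frac{\chi}{2\pi}\cos\theta&\frac{\chi}{2\pi}\sin\theta&\frac{\chi}{2\pi}\cos2\theta&\frac{\chi}{2\pi}\sin2\theta
\end{array}
\]

\begin{proposition}[Strict monotonicity]\label{prop:monotone}
If $0\leq\eta<\tilde\eta<1$ and $T(\eta)<\infty$, then $\Ttr(\tilde\eta)<T(\eta)$.
\end{proposition}

\begin{proof}
Fix a trajectory with lifespan $T(\eta)$. Since $k_3$ is nondecreasing and $\partial\cD\subset\{k_3\leq0\}$, we have $k_3\leq0$, and hence $\varrho\leq\cos^2\theta$, along it.

\emph{Step 1 (The angle as a parameter).} We claim that $F>0$ along the trajectory. In the vertex phase, $F$ is positive up to its only zero $\theta_\vv\in(\pi/4,\pi/2)$. By uniqueness for the first equation in \eqref{eq:planar}, the angle cannot reach $\theta_\vv$ while $\varrho>0$. Suppose that the trajectory switches to an edge, at the angle $\theta_1$. On the vertical edge, $\theta_1=0$ would give a constant trajectory, so $\theta_1>0$ and $F>0$. On a horizontal edge with $\theta_1\geq\pi/4$, the angle would stay in $[\pi/4,\theta_1]$ and be nonincreasing. Then $\varrho$ would be nondecreasing by \eqref{eq:planar}, and the lifespan would be infinite. Hence, $\theta_1<\pi/4$, the angle stays below $\pi/4$, and $F>0$. This proves the claim.

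Thus, $\theta$ increases to a limit $\theta_*\in(0,\pi/2]$. Moreover, $\varrho\to0$. If $\theta_*<\pi/2$, this holds because the end point is not in $\cD$. If $\theta_*=\pi/2$, it holds because $\varrho\leq\cos^2\theta$. Using $\theta$ as a parameter, we find
\begin{equation}\label{eq:quadrature}
\frac{\mathrm d\varrho}{\mathrm d\theta}=\frac RF\,\varrho-3\sin\theta\cos\theta,\qquad\varrho(0)=1-\eta,\qquad T(\eta)=\int_0^{\theta_*}\frac\varrho F\dd\theta.
\end{equation}
In each phase, the ratio $R/F\geq0$ depends only on $\theta$, because the factor $\chi$ cancels.

\emph{Step 2 (Comparison).} For the field $\tilde\eta$, take the trajectory with the same vertex and edge that switches when its angle reaches $\theta_1$. It never switches if the original one does not. Since the equation in \eqref{eq:quadrature} is linear, the new trajectory has
\[
\tilde\varrho=\varrho-(\tilde\eta-\eta)\,w,\qquad w(\theta)\coloneqq\exp\int_0^\theta\frac RF\dd\theta'\geq1.
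\]
So $\tilde\varrho$ first vanishes at an angle $\tilde\theta\in(0,\theta_*)$. By \eqref{eq:coordinates}, the corresponding point lies in $\Sigma$. There $F>0$, so the new trajectory ends transversally.

As $\tilde\theta<\theta_*$, its lifespan is smaller than $T(\eta)$ provided that, for fixed $\theta<\tilde\theta$, the integrand $\varrho/F$ is nonincreasing in the field on $[\eta,\tilde\eta]$. This is clear in the vertex phase and on the vertical edge, where $F$ depends only on $\theta$. On a horizontal edge, we must check that $\varrho/\chi$ is nonincreasing. If $\theta_1=0$, then $\chi=1$. Otherwise, \eqref{eq:coordinates} gives
\[
\partial_\eta\log\varrho=-\frac w\varrho,\qquad\partial_\eta\log p=-\frac{w}{\sin^2\theta+\varrho}\geq-\frac w\varrho,\qquad\partial_\eta\log p_1\leq0.
\]
By \eqref{eq:chi}, the factor $(1-\chi^2)/\chi^2$ lies in $[0,1]$, and
\[
\partial_\eta\log\chi=\frac{1-\chi^2}{\chi^2}\,\partial_\eta\log\frac p{p_1}\geq-\frac w\varrho=\partial_\eta\log\varrho.
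\]
This concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prisms}]
We first compute the lifespan in weak fields.

\emph{Step 1 (Weak fields).} We claim that
\begin{equation}\label{eq:weak}
T(\eta)=\frac\pi\sigma\log\frac1{2\eta}+o(1)\qquad\text{as $\eta\to0^+$.}
\end{equation}
As long as a trajectory has $k_3\leq0$, we have $|k_3|\leq\eta$ and $|k_3|/\cos\theta\leq|k_3|^{2/3}$. Hence, \eqref{eq:SW} gives
\begin{equation}\label{eq:p-sin}
(1-\eta^{2/3})\sin\theta\leq p\leq\sin\theta.
\end{equation}
In the vertex phase, the table and \eqref{eq:p-sin} show that
\begin{equation}\label{eq:seed}
\frac{\mathrm dk_3}{\mathrm dp}\geq cp,\qquad\text{and}\qquad\frac{\mathrm dk_3}{\mathrm dp}=(1+o(1))\,p\quad\text{as $p,\eta\to0$.}
\end{equation}

Consider a trajectory with finite lifespan. As in the previous proof, $k_3\leq0$ along it and $\varrho\to0$ at its end. By \eqref{eq:coordinates}, its final values satisfy $\cos^3\theta_*\leq\eta$ and $p_*=\sin^3\theta_*=1-o(1)$. In the vertex phase and on horizontal edges, the angle is at most $\theta_\vv$. So, for small $\eta$, the trajectory ends on a vertical edge. Since $k_3$ rises by at most $\eta$ before the switch, \eqref{eq:seed} yields first $p_1\leq C\sqrt\eta$ and then $p_1\leq(1+o(1))\sqrt{2\eta}$. By \eqref{eq:p-sin}, the time spent on the vertical edge is
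\begin{equation}\label{eq:vertical}
\int_{p_1}^{p_*}\frac{\mathrm dp}{\alpha\sin\theta}=\frac{1+O(\eta^{2/3})}{\alpha}\log\frac{p_*}{p_1}.
\end{equation}
As $\alpha\leq\sigma/(2\pi)$, this gives the lower bound in \eqref{eq:weak}.

For the upper bound, fix $\delta\in(0,1)$ and a vertex with $\alpha=\sigma/(2\pi)$. Switch to the vertical edge when $p=(1-\delta)\sqrt{2\eta}$. For small $\eta$, this happens at a time $o(1)$, and $k_3<0$ at that time by \eqref{eq:seed}. Afterwards, $k_3$ is constant and $p'\geq\alpha p$, so the lifespan is finite. We conclude by using \eqref{eq:vertical} and letting $\delta\to0$.

\emph{Step 2 (Conclusion).} Let $s\in(0,\infty)$. If $\eta<\eta_*(s)$, then $T(\eta)>s$ and Theorem \ref{thm:existence} applies. If $\eta_*(s)<\eta<1$, there is $\eta_0<\eta$ with $T(\eta_0)\leq s$. Then $\Ttr(\eta)<s$ by Proposition \ref{prop:monotone}, and Theorem \ref{thm:nonexistence} applies. If $s=\infty$, then \eqref{eq:weak} and Proposition \ref{prop:monotone} give $\Ttr(\eta)<\infty$ for every $\eta\in(0,1)$, and Theorem \ref{thm:nonexistence} applies again.

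By \eqref{eq:small-s}, we have $\eta_*(s)<1$. So \eqref{eq:limit} follows from the remarks preceding the proof of Theorem \ref{thm:polyhedra}. Finally, $T$ is nonincreasing by Proposition \ref{prop:monotone}, and we obtain \eqref{eq:asymptotics} by inverting \eqref{eq:small-s}, with $a_\Omega=1/(2\pi)$, and \eqref{eq:weak}.
\end{proof}

Formula \eqref{eq:quadrature} expresses every lifespan through quadratures. For instance, on a horizontal edge with $t_1=0$, it gives
\[
\varrho\,\sqrt{\cos2\theta}=\frac12-\eta+\frac12(\cos2\theta)^{3/2}.
\]
This trajectory therefore has infinite lifespan for $\eta<1/2$, as stated in the introduction.

\begin{thebibliography}{99}

\bibitem{aharoni}
{\sc A. Aharoni}: \emph{Introduction to the Theory of Ferromagnetism}, 2nd ed., Oxford University Press (2000).

\bibitem{alouges}
{\sc F. Alouges, G. Di Fratta, B. Merlet}: \emph{Liouville type results for local minimizers of the micromagnetic energy}, Calc. Var. PDE 53, 525--560 (2015).

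\bibitem{andersson}
{\sc J. Andersson, H. Shahgholian, G. S. Weiss}: \emph{Uniform regularity close to cross singularities in an unstable free boundary problem}, Comm. Math. Phys. 296, 251--270 (2010).

\bibitem{bance}
{\sc S. Bance et al.}: \emph{Grain-size dependent demagnetizing factors in permanent magnets}, J. Appl. Phys. 116, 233903 (2014). Also arXiv:1603.08239.

\bibitem{brown}
{\sc W. F. Brown}: \emph{Virtues and weaknesses of the domain concept}, Rev. Mod. Phys. 17, 15--19 (1945).

\bibitem{crandall.rabinowitz}
{\sc M. G. Crandall, P. H. Rabinowitz}: \emph{Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems}, Arch. Ration. Mech. Anal. 58, 207--218 (1975).

\bibitem{desimone.large}
{\sc A. De Simone}: \emph{Energy minimizers for large ferromagnetic bodies}, Arch. Ration. Mech. Anal. 125, 99--143 (1993).

\bibitem{desimone.small}
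{\sc A. De Simone}: \emph{Hysteresis and imperfection sensitivity in small ferromagnetic particles}, Meccanica 30, 591--603 (1995).

\bibitem{fischbacher}
{\sc J. Fischbacher et al.}: \emph{Micromagnetics of rare-earth efficient permanent magnets}, J. Phys. D 51, 193002 (2018). Also arXiv:1903.11922.

\bibitem{gilbarg.trudinger}
{\sc D. Gilbarg, N. S. Trudinger}: \emph{Elliptic Partial Differential Equations of Second Order}, Classics in Mathematics, Springer (2001).

\bibitem{hartmann}
{\sc U. Hartmann}: \emph{Origin of Brown's coercive paradox in perfect ferromagnetic crystals}, Phys. Rev. B 36, 2331 (1987).

\bibitem{jaeger.kaul}
{\sc W. J\"ager, H. Kaul}: \emph{Uniqueness and stability of harmonic maps and their Jacobi fields}, Manuscripta Math. 28, 269--291 (1979).

\bibitem{james.kinderlehrer}
{\sc R. D. James, D. Kinderlehrer}: \emph{Frustration in ferromagnetic materials}, Contin. Mech. Thermodyn. 2, 215--239 (1990).

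\bibitem{mazya.mcowen}
{\sc V. Maz'ya, R. McOwen}: \emph{Differentiability of solutions to second-order elliptic equations via dynamical systems}, J. Differential Equations 250, 1137--1168 (2011).

\bibitem{rave}
{\sc W. Rave, K. Ramst\"ock, A. Hubert}: \emph{Corners and nucleation in micromagnetics}, J. Magn. Magn. Mater. 183, 329--333 (1998).

\bibitem{balakrishna.james}
{\sc A. Renuka Balakrishna, R. D. James}: \emph{A tool to predict coercivity in magnetic materials}, Acta Mater. 208, 116697 (2021). Also arXiv:2012.09320.

\bibitem{size.shape}
\emph{Role of size and shape in reversal of single permanent magnetic particles}, preprint, arXiv:2612.35991 (2026).

\bibitem{schabes.bertram}
{\sc M. E. Schabes, H. N. Bertram}: \emph{Magnetization processes in ferromagnetic cubes}, J. Appl. Phys. 64, 1347--1357 (1988).

\bibitem{schmidts.kronmueller}
{\sc H. F. Schmidts, H. Kronm\"uller}: \emph{Size dependence of the nucleation field of rectangular ferromagnetic parallelepipeds}, J. Magn. Magn. Mater. 94, 220--234 (1991).

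\bibitem{shtrikman.treves}
{\sc S. Shtrikman, D. Treves}: \emph{On the resolution of Brown's paradox}, J. Appl. Phys. 31, S72--S73 (1960).

\bibitem{stoner.wohlfarth}
{\sc E. C. Stoner, E. P. Wohlfarth}: \emph{A mechanism of magnetic hysteresis in heterogeneous alloys}, Phil. Trans. R. Soc. London A 240, 599--642 (1948).

\bibitem{thiaville}
{\sc A. Thiaville, D. Tom\'a\v{s}, J. Miltat}: \emph{On corner singularities in micromagnetics}, Phys. Status Solidi A 170, 125--135 (1998).

\end{thebibliography}
\end{document}
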